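\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\PV}{\mathrm{PV}_1}
\newcommand{\APC}{\mathrm{APC}_1}
\newcommand{\SOT}{\mathrm{S}^1_2}
\newcommand{\zo}{\{0,1\}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\LB}{\mathrm{LB}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\addr}{\mathrm{addr}}
\newcommand{\Eval}{\mathit{Eval}}
\newcommand{\TT}{\mathit{TT}}
\newcommand{\Step}{\mathit{Step}}
\newcommand{\Min}{\mathit{Min}}
\newcommand{\Reduce}{\mathit{Reduce}}
\newcommand{\Refute}{\mathit{Refute}}

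\begin{document}

\title{\textbf{A Feasibly Constructive Proof of\\ Nearly Cubic Formula Lower Bounds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Cook's theory $\PV$ of polynomial-time reasoning proves an $n^{3-o(1)}$ lower bound on the De Morgan formula size of an explicit function in~$\mathsf P$. This matches the best exponent known by any method. The best exponent previously proved in~$\PV$ was~$3/2$. We also prove in~$\PV$ lower bounds of $\Omega(n^2/\log^2 n)$ for branching programs and $\Omega(n^2/(\log n\log\log n))$ for formulas with arbitrary binary gates. For these three models, and up to lower-order factors, this answers the question of M\"uller and Pich~\cite{MP20} whether $\PV$ proves known lower bounds in their succinct formalization. As a consequence, all three bounds have deterministic polynomial-time refuters.

The classical proofs obtain a hard truth table by counting, which $\PV$ is not known to support. We replace counting by diagonalization. A formula that is too small gives a compression algorithm, and this algorithm shortens the formula's own description until it fits into the formula's input.
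\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Lower bounds on formula size are among the oldest results of complexity theory. Subbotovskaya~\cite{Sub61} proved that parity needs De Morgan formulas of size $\Omega(n^{3/2})$, and Khrapchenko~\cite{Khr71} improved this to~$n^2$. Andreev~\cite{And87} passed the quadratic bound by combining random restrictions with a counting argument. H{\aa}stad's shrinkage theorem~\cite{Has98} then gave the bound $n^{3-o(1)}$ for Andreev's function. Later improvements~\cite{Tal14,Tal17} concern logarithmic factors. For formulas with arbitrary binary gates and for branching programs, the best bounds remain Nechiporuk's $\Omega(n^2/\log n)$ and $\Omega(n^2/\log^2 n)$~\cite{Nec66}, which also rest on counting.

We show that, up to lower-order factors, all three records can be reached by proofs that use only polynomial-time concepts.

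\paragraph{Formalizing lower bounds in logical theories.}
Razborov~\cite{Raz95} showed that many circuit lower bounds can be proved in Cook's theory~$\PV$~\cite{Coo75}, provided that the whole truth table of the hard function counts as a feasible object. In the \emph{succinct} formalization, only objects of size polynomial in the number of variables are available. M\"uller and Pich~\cite{MP20} asked whether $\PV$ proves known lower bounds in this form. They gave proofs for constant-depth and monotone circuits in the theory~$\APC$, which adds a weak pigeonhole principle to~$\PV$.

For formulas, Carmosino, Kabanets, Kolokolova, Oliveira and Tsintsilidas~\cite{CKK25} proved the $n^{3/2}$ bound for parity in~$\PV$; see also the survey~\cite{Oli25}. To our knowledge this is the strongest formula lower bound previously proved in that theory.

\paragraph{Polynomial-time reasoning and refuters.}
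A succinct lower bound for a function~$f$ says that for every small formula~$F$ there is an input~$u$ with $F(u)\ne f(u)$. A proof in~$\PV$ yields a \emph{refuter}: a deterministic polynomial-time algorithm that finds $u$ from~$F$. So the logical question contains an algorithmic one.

Chen, Jin and Williams~\cite{CJW20} constructed \emph{explicit obstructions} for De Morgan formulas of size~$n^{2-\epsilon}$. These are polynomial-time computable lists of input-output pairs with which no such formula agrees. They also showed that explicit obstructions for size~$n^{2+\epsilon}$ would imply exponential formula lower bounds for the class~$\mathsf E$. We are not aware of an earlier deterministic refuter, for a function in~$\mathsf P$, against size~$n^{2+\epsilon}$.

\paragraph{The difficulty of formalizing cubic bounds in $\PV$.}
Andreev's function $A(y,x)$ uses $\log n$ parities of~$x$ as an address into a table~$y$ of length~$n$. The classical proof has two steps. It first fixes a table~$y$ that needs formulas of size nearly~$n$. It then shows that a random restriction of~$x$ shrinks any formula for $A(y,\cdot)$ by a factor of nearly~$n^2$, while leaving a formula for the table.

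The second step averages over exponentially many restrictions. The first step is a more serious obstacle. Constructing a hard table in polynomial time would itself give exponential formula lower bounds for~$\mathsf E$. It would suffice to find a table that one particular compression algorithm fails to compress. The existence of such a table is an instance of the retraction weak pigeonhole principle, which in relativized form is unprovable even in extensions of~$\PV$~\cite{KLOR26}.

\paragraph{Our main result.}
Both obstacles can be avoided by a small change to the hard function.

\begin{theorem}[Main theorem, informal]\label{thm:informal}
There is an explicit function in~$\mathsf P$ for which $\PV$ proves a De Morgan formula lower bound of $n^{3-o(1)}$. For similar functions, $\PV$ proves lower bounds of $\Omega(n^2/(\log n\log\log n))$ for formulas with arbitrary binary gates and $\Omega(n^2/\log^2 n)$ for branching programs.
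\end{theorem}

The precise statements are Theorems \ref{thm:main} and~\ref{thm:nechiporuk}. They give refuters at these sizes, and polynomial-size extended Frege proofs of the corresponding tautologies. For parity, we raise the bound provable in~$\PV$ from $n^{3/2}$ to $n^{2-\epsilon}$ (Theorem~\ref{thm:parity}).

Our hard function contains Andreev's function as a subfunction, but is not equal to it. We do not know whether $\PV$ proves a superquadratic bound for Andreev's function itself. Also, our De Morgan bound loses a factor $n^{O(\log\log\log n/\log\log n)}$, where the classical proof loses only logarithmic factors.

\paragraph{Our techniques.}
We first make shrinkage deterministic. A formula is cut into pieces so small that exhaustive search on them takes polynomial time. The method of conditional expectations finds a restriction under which the pieces shrink, and we repeat. The shrinkage theorem itself is never formalized. For the bound $n^{3-\epsilon}$ we need only finitely many instances of it, and $\PV$ verifies these by computation.

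Deterministic shrinkage turns a small formula~$F$ for Andreev's function into an algorithm that compresses every table of $n$ bits into $n/2$ bits. The compressor depends on~$F$. The \emph{decompressor} does not, because all it does is print the truth table of a given formula. We can therefore build the decompressor into the hard function.

Our function~$H$ has two branches. The first is Andreev's function. The second decompresses its input repeatedly, reads the result as a formula, evaluates that formula on the same input, and negates the answer. The refuter compresses the description of~$F$ repeatedly. If some block is not compressed correctly, the refuter finds an error of~$F$ on the first branch. Otherwise it arrives at an $n$-bit description of~$F$, on which $F$ is wrong on the second branch. The inputs examined depend on~$F$, so this does not give explicit obstructions.

\paragraph{Related work.}
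Cutting a formula into small pieces and shrinking it over many rounds is due to Impagliazzo, Meka and Zuckerman~\cite{IMZ19}, and was developed further in~\cite{KRT17,Tal14,CJW20}. Lemma~\ref{lem:cut} is a version of their decomposition.

Iterating a length-doubling map along a tree is the construction of Goldreich, Goldwasser and Micali~\cite{GGM86}. Paris, Wilkie and Woods~\cite{PWW88} combined such an iteration with diagonalization to prove the weak pigeonhole principle in a stronger theory; see also~\cite{Jer04,Kor22}. Santhanam and Williams~\cite{SW14} compress the description of a \emph{uniform} circuit family in order to diagonalize against it. Kraj\'{\i}\v{c}ek and Oliveira~\cite{KO17} used that idea to show that certain circuit upper bounds are unprovable in~$\PV$. Our formulas are nonuniform, and the compressor comes from the lower bound argument itself.

Refuters were studied systematically in~\cite{CJSW21}. For certain fixed problems, refuters and feasible lower bound proofs are known to be equivalent to forms of the weak pigeonhole principle~\cite{CTW23,CLO24}. Recent work treats the lower bound for parity against~$\mathsf{AC}^0$ in subtheories of~$\APC$~\cite{CLOW26}, and extracts refuters for linear-size circuits from gate elimination~\cite{CDJ26}.

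\paragraph{Remainder of the paper.}
Section~\ref{sec:prelims} fixes the models, defines the hard function, and states the shrinkage theorem. Section~\ref{sec:refuter} constructs the refuter for De Morgan formulas. These two sections use no logic. Section~\ref{sec:formal} carries out the argument in~$\PV$. Section~\ref{sec:further} treats the other two models and parity, and gives a general theorem on removing counting arguments.

\section{Preliminaries}\label{sec:prelims}

Logarithms are in base two, and $[t]=\{1,\dots,t\}$. Except in Section~\ref{sec:parity}, we have
\[
n=2^k,\qquad k\ge 16,\qquad m=\lfloor n/k\rfloor .
\]
The positions of a string $y\in\zo^n$ are indexed by $a\in\zo^k$, and $y[a]$ is the bit in position~$a$.

\subsection{Formulas and branching programs}

A \emph{formula} is a binary tree whose leaves are labeled by literals or constants, and whose inner nodes are labeled by binary Boolean functions. It is a \emph{De Morgan formula} if every gate is $\wedge$ or~$\vee$. Its \emph{size} is its number of leaves.\footnote{Counting constant leaves is only a convenience, since they can be eliminated in the usual way. See the proof of Theorem~\ref{thm:nechiporuk}.} Substituting constants or literals for variables does not change the size. We write $L(\phi)$ for the least size of a De Morgan formula equivalent to~$\phi$.

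A \emph{branching program} of size~$s$ has inner nodes $1,\dots,s$, two sinks $s+1$ and $s+2$ with values $0$ and~$1$, and a start node. Each inner node is labeled by a variable and has two successors with larger numbers, one for each value of the variable.

We denote the models of De Morgan formulas, general binary formulas and branching programs by $\DM$, $\BF$ and~$\BP$. A \emph{device} is a member of one of these models.

A formula on $v$ variables is coded in prefix notation, with $\lceil\log(2v+18)\rceil$ bits for each symbol. A branching program is coded by a list of $3s+2$ numbers: its size, its start node, and the variable and successors of each inner node. Each number is written in binary, with a continuation flag after every bit. Both codes are prefix-free.

For a model~$\cM$, the function $\Eval_\cM(w,u)$ parses a prefix of~$w$ as a device on $|u|$ variables and returns the value of that device on~$u$. It returns~$0$ if no prefix is a code. Thus padding a code does not change its meaning. We omit $\cM$ when it is clear. Set
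\[
h=\Bigl\lfloor \frac{n}{4\lceil\log(2k+18)\rceil}\Bigr\rfloor
\qquad\text{and}\qquad
h'=\Bigl\lfloor \frac{n}{20k}\Bigr\rfloor .
\]

\begin{lemma}\label{lem:codes}
\begin{description}
\item[\rm (a)] On $k$ variables, a formula of size at most~$h$, or a branching program of size at most~$h'$, has a code of at most $n/2$ bits.
\item[\rm (b)] On $2n+1$ variables, a formula of size at most~$n^3$, or a branching program of size at most~$n^2$, has a code of at most $n^4$ bits.
\end{description}
\end{lemma}

\begin{proof}
A formula of size~$s$ has $2s-1$ symbols. This gives (a) for formulas. It also gives~(b), since there each symbol takes at most $k+3$ bits and $2(k+3)\le n$. For branching programs, the two code lengths are at most $(3h'+2)\cdot 2k\le 10h'k\le n/2$ and $(3n^2+2)(4k+2)\le n^4$.
\end{proof}

\subsection{The hard function}

We view the first $km$ bits of $x\in\zo^n$ as a $k\times m$ matrix. Let $\addr(x)\in\zo^k$ be the vector of parities of its rows. \emph{Andreev's function} is
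\[
A(y,x)=y[\addr(x)],\qquad y,x\in\zo^n .
\]

Fix a model~$\cM$. The \emph{truth table map} $\TT\colon\zo^{n/2}\to\zo^n$ is given by $\TT(w)[a]=\Eval(w,a)$. If the length of a string~$v$ is a multiple of~$n/2$, then $\Step(v)$ is obtained by cutting $v$ into blocks of $n/2$ bits and applying $\TT$ to each block. So $\Step$ doubles the length of its argument, and the $3k$-fold iterate $\Step^{3k}$ maps $n$ bits to $n^4$ bits.

\begin{definition}[Hard function]\label{def:H}
For $y,x\in\zo^n$, let
\begin{align*}
H_\cM(0,y,x)&=A(y,x),\\
H_\cM(1,y,x)&=1-\Eval\bigl(\Step^{3k}(y),\,(1,y,x)\bigr).
\end{align*}
\end{definition}

Computing $H_\cM$ takes fewer than $2n^3$ applications of~$\TT$ and one further evaluation. Hence $H_\cM\in\mathsf P$. We extend it to other input lengths by using the largest possible~$n$ and ignoring the extra bits. A lower bound for the lengths $2n+1$ then gives one for all large lengths, by setting the extra bits to zero.

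\subsection{Restrictions and shrinkage}

A \emph{$p$-random restriction}~$\tau$ treats the variables independently. It leaves each one free with probability~$p$, and otherwise sets it to a uniformly random bit. We use Tal's sharp form of H{\aa}stad's shrinkage theorem. The additive~$1$ appears because our constants have size one.

\begin{theorem}[\cite{Has98,Tal14}]\label{thm:tal}
There is a constant~$C$ such that, for every De Morgan formula~$\phi$ of size~$s$ and every $0<p<1$, a $p$-random restriction~$\tau$ satisfies
\[
\mathbb E\,[L(\phi|_\tau)]\le 1+C\,(p^2s+p\sqrt s).
\]
\end{theorem}

We need restrictions that preserve parities. Let $t\ge2$, and let $\Omega_t$ be the set of pairs $(i,c)$ where $i\in[t]$ and $c\in\zo^t$ has even weight. Write $e_i$ for the $i$-th unit vector.

\begin{definition}[Group restriction]
Suppose the variables form $N$ groups $x_1,\dots,x_N$ of $t$ variables each. A \emph{group restriction} is a tuple $\rho\in\Omega_t^N$. It defines a map $z\mapsto\rho(z)$ from $\zo^N$ to $\zo^{Nt}$: if $\rho_g=(i,c)$, then group~$g$ of~$\rho(z)$ is $c\oplus z_ge_i$.
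\end{definition}

The parity of group~$g$ of~$\rho(z)$ is~$z_g$. Each coordinate of~$\rho(z)$ is a constant or a literal in~$z$. Substituting these into a formula~$\phi$ gives a formula~$\phi|_\rho$ with $\phi|_\rho(z)=\phi(\rho(z))$.

\begin{definition}\label{def:sigma}
Let $\sigma(t)$ be the least integer such that $\mathbb E\,[L(\phi|_\rho)]\le\sigma(t)$ for every De Morgan formula~$\phi$ of size at most~$t^2$ on $t^2$ groups. Here $\rho$ is uniform in~$\Omega_t^{t^2}$.
\end{definition}

Clearly $1\le\sigma(t)\le t^2$.

\begin{lemma}\label{lem:sigma}
$\sigma(t)=O(\log^2t)$.
\end{lemma}

\begin{proof}
Let $t\ge9$ and $p=4(\ln t)/t<1$, and draw a $p$-random restriction~$\tau$. In a group where $\tau$ leaves some variable free, keep a uniformly chosen free variable and set the other free variables to random bits. In any other group, choose a variable uniformly and make it free again.

The groups are independent. By symmetry, the position of the free variable in a group is uniform, and given this position the other $t-1$ bits are uniform. Replace the free variable of group~$g$ by the literal of~$z_g$ that makes the parity of the group equal to~$z_g$. The result is a uniform group restriction~$\rho$.

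If $\tau$ leaves a variable free in every group, then $\phi|_\rho$ is a substitution instance of~$\phi|_\tau$, so $L(\phi|_\rho)\le L(\phi|_\tau)$. This condition fails with probability at most $t^2e^{-pt}=t^{-2}$, and $L(\phi|_\rho)\le t^2$ always holds. Theorem~\ref{thm:tal} therefore gives
\[
\mathbb E\,[L(\phi|_\rho)]\le 2+C(p^2t^2+pt)=O(\log^2t).\qedhere
\]
\end{proof}

\section{A refuter for De Morgan formulas}\label{sec:refuter}

\subsection{One round of shrinkage}

We start with the decomposition into pieces~\cite{IMZ19,Tal14}. The proof is included because it will be formalized later.

\begin{lemma}\label{lem:cut}
Given $\ell\ge2$ and a De Morgan formula~$G$ of size~$s$, one can compute in polynomial time an equivalent formula $T(G_1,\dots,G_q)$ with the following properties. The top part~$T$ is a tree of $\wedge$ and $\vee$ gates with $q\le\max\{1,6s/\ell\}$ leaves. Each piece~$G_j$ is a De Morgan formula of size at most~$\ell$.
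\end{lemma}

\begin{proof}
If $s<\ell$, take $q=1$. Otherwise call a node \emph{heavy} if its subformula has size at least~$\ell$, and \emph{light} if not. The root is heavy and the leaves are light. The \emph{type} of a heavy node is its number of heavy children.

Suppose there are $d$ nodes of type~$0$. Their subformulas are disjoint, so $d\le s/\ell$. There are $d-1$ nodes of type~$2$. The nodes of type~$1$ form maximal paths, and each path ends directly above its own node of type $0$ or~$2$. So there are fewer than $2d$ paths.

The \emph{weight} of a node of type~$1$ is the size of the subformula at its light child. These subformulas are disjoint from each other and from the subformulas at the nodes of type~$0$. Hence the total weight is at most $s-d\ell$.

Cut each path greedily into segments of weight at most $\ell-1$. Two consecutive segments have total weight at least~$\ell$, so a path of weight~$W$ has at most $2W/\ell+1$ segments. The total number of segments is at most
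\[
2(s-d\ell)/\ell+2d=2s/\ell .
\]

A segment together with its light subformulas is a formula $B[\xi]$ of size at most~$\ell$. Here the single leaf~$\xi$ stands for the subformula below the segment. Only $\wedge$ and $\vee$ gates lie above~$\xi$, so $B[0]\le B[1]$ on every input, and
\begin{equation}\label{eq:segment}
B[\xi]\equiv B[0]\vee(B[1]\wedge\xi).
\end{equation}
Replace each segment by the right-hand side, in which $\xi$ still occurs once. The pieces are the formulas $B[0]$ and~$B[1]$, and the two light subformulas below each node of type~$0$. Their number is at most $4s/\ell+2d\le6s/\ell$.
\end{proof}

\begin{theorem}\label{thm:round}
Let $t\ge2$ and $s\ge1$ be integers, and let $G$ be a De Morgan formula of size at most $st^2$ on $N$ groups of $t$ variables. In time polynomial in $s$, $N$ and~$2^{t^3}$, one can compute a group restriction~$\rho$ and a De Morgan formula~$G'$ such that
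\[
\size(G')\le6\sigma(t)\,s
\qquad\text{and}\qquad
G'(z)=G(\rho(z))\ \text{ for all }z\in\zo^N .
\]
\end{theorem}

\begin{proof}
We may assume $N\ge t^2$, by adding dummy groups and setting their variables~$z_g$ to zero at the end. Lemma~\ref{lem:cut} with $\ell=t^2$ gives $T(G_1,\dots,G_q)$ with $q\le6s$. For each~$j$, fix a set~$I_j$ of exactly $t^2$ groups that contains all the variables of~$G_j$.

The cost $c_j(\rho)=L(G_j|_\rho)$ depends only on the coordinates of~$\rho$ in~$I_j$. Exhaustive search computes this cost, and a formula attaining it, in time $2^{O(t^3)}$. By Definition~\ref{def:sigma}, the average of~$c_j$ is at most~$\sigma(t)$.

We choose $\rho_1,\dots,\rho_N$ in order. When the first $g$ coordinates have been chosen, let
\[
\Phi_g=\sum_{j=1}^q\mathbb E\,[\,c_j\mid\rho_1,\dots,\rho_g\,].
\]
Each term is an average over at most $|\Omega_t|^{t^2}\le2^{2t^3}$ tuples, so $\Phi_g$ can be computed exactly. The number $\Phi_{g-1}$ is the average of~$\Phi_g$ over the choices of~$\rho_g$. Choosing $\rho_g$ to minimize~$\Phi_g$ thus ensures $\Phi_g\le\Phi_{g-1}$. At the end,
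\[
\sum_jc_j(\rho)=\Phi_N\le\Phi_0\le q\,\sigma(t)\le6\sigma(t)\,s .
\]
Let $G'_j$ be the smallest formula found for~$G_j|_\rho$, and put $G'=T(G'_1,\dots,G'_q)$.
\end{proof}

\subsection{Iterating shrinkage}

\begin{lemma}\label{lem:iterate}
Let $t\ge2$, $s\ge1$ and $r\ge0$ be integers. Let $G$ be a De Morgan formula of size at most $st^{2r}$ whose variables form a $K\times t^r$ matrix. In time polynomial in $s$, $K$, $t^r$ and~$2^{t^3}$, one can compute a De Morgan formula~$\psi$ on $K$ variables and a composition~$\pi$ of group restrictions such that:
\begin{description}
\item[\rm (a)] $\size(\psi)\le s\,(6\sigma(t))^r$.
\item[\rm (b)] For every $a\in\zo^K$, the matrix $\pi(a)$ has row parities~$a$, and $\psi(a)=G(\pi(a))$.
\end{description}
\end{lemma}

\begin{proof}
Starting from $G^{(0)}=G$, we construct formulas~$G^{(i)}$ on $K\times t^{r-i}$ matrices with
\begin{equation}\label{eq:sizes}
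\size(G^{(i)})\le s\,(6\sigma(t))^i\,t^{2(r-i)} .
\end{equation}
Given $G^{(i-1)}$, split each row of its matrix into groups of $t$ variables. Apply Theorem~\ref{thm:round} with $s(6\sigma(t))^{i-1}t^{2(r-i)}$ in place of~$s$. This gives a restriction~$\rho^{(i)}$ and a formula~$G^{(i)}$ satisfying~\eqref{eq:sizes}.

Place each new variable in the row of its group. Then $\rho^{(i)}(z)$ and~$z$ have the same row parities. Take $\psi=G^{(r)}$ and $\pi=\rho^{(1)}\circ\dots\circ\rho^{(r)}$. Since $6\sigma(t)\le6t^2\le t^5$, all sizes are at most $st^{7r}$, which gives the time bound.
\end{proof}

The next definition records what the refuter needs from shrinkage. It makes sense in each of the three models, and it does not assume that $F$ computes any particular function.

\begin{definition}[Address reduction]\label{def:reduction}
Let $F$ be a device on $2n+1$ variables and let $y\in\zo^n$. An \emph{address reduction} of~$F$ at~$y$ consists of a string $w\in\zo^{n/2}$ and strings $x^a\in\zo^n$, one for each $a\in\zo^k$, such that
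\[
\addr(x^a)=a\qquad\text{and}\qquad\TT(w)[a]=F(0,y,x^a).
\]
\end{definition}

For each $t\ge2$ with $t^3\le k$, let $r_t$ be the largest integer with $t^{r_t}\le m$. Define
\begin{equation}\label{eq:S}
s_t=\Bigl\lfloor\frac{h}{(6\sigma(t))^{r_t}}\Bigr\rfloor
\qquad\text{and}\qquad
S(n)=\max_t\ s_t\,t^{2r_t}.
\end{equation}
Since $2^{t^3}\le n$, the number $S(n)$ is computable in time polynomial in~$n$. Also $S(n)\le hm^2\le n^3$.

\begin{lemma}\label{lem:reduce}
There is a polynomial-time algorithm $\Reduce(F,y)$ that returns an address reduction of~$F$ at~$y$ whenever $F$ is a De Morgan formula of size at most~$S(n)$.
\end{lemma}

\begin{proof}
Let $t$ attain the maximum in~\eqref{eq:S}. Then $s_t\ge1$, because $\size(F)\ge1$. In $F(0,y,x)$, set to zero all variables of~$x$ except those in the first $t^{r_t}$ columns of the matrix. Apply Lemma~\ref{lem:iterate} with $K=k$, $r=r_t$ and $s=s_t$.

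The resulting formula~$\psi$ has size at most~$h$. By Lemma~\ref{lem:codes}(a), its code can be padded to a string~$w$ of $n/2$ bits. Let $x^a$ be $\pi(a)$, extended by zeros. Lemma~\ref{lem:iterate}(b) gives both conditions of Definition~\ref{def:reduction}.
\end{proof}

\begin{lemma}\label{lem:growth}
Suppose $t\ge2$, $t^3\le k$ and $6\sigma(t)\le t^\delta$, where $\delta\le1/2$. Then $S(n)\ge n^{3-\delta}/(64k^4)$. Consequently,
\[
S(n)\ge n^{3-O(\log\log\log n/\log\log n)} .
\]
\end{lemma}

\begin{proof}
Since $k\ge16$, we have $h\ge n/(8k)\ge\sqrt n$. Also $(6\sigma(t))^{r_t}\le m^\delta\le n^\delta\le h$. Therefore
\[
s_t\ge\frac{h}{2n^\delta}\ge\frac{n^{1-\delta}}{16k}.
\]
Next, $t^{r_t}>m/t\ge n/(2kt)$ and $t^2\le k$, so $t^{2r_t}\ge n^2/(4k^3)$. Multiplying gives the first claim. For the second, take $t=\lfloor k^{1/3}\rfloor$. By Lemma~\ref{lem:sigma}, we can take $\delta=O(\log\log t/\log t)$.
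\end{proof}

\subsection{Compressing a formula with itself}

The following algorithm works in any of the three models, given a subroutine $\Reduce$ that computes address reductions.

\begin{algorithm}\label{alg:refute}
Algorithm $\Refute(F)$
\begin{tabbing}
\underline{Input:} a device $F$ on $2n+1$ variables whose code has at most $n^4$ bits.\\
\underline{Output:} a string $u\in\zo^{2n+1}$.\\
\underline{Procedure:}\\
~~~~\=Let $v_{3k}$ be the code of $F$, padded to $n^4$ bits\\
\>For $j=3k$ down to $1$\\
\>~~~~\=Cut $v_j$ into $2^j$ blocks of $n$ bits\\
\>\>For each block $y$\\
\>\>~~~~\=Compute $(w,(x^a)_a)=\Reduce(F,y)$\\
\>\>\>If $\TT(w)[a]\ne y[a]$ for some $a$, output $(0,y,x^a)$ and halt\\
\>\>Endfor\\
\>\>Let $v_{j-1}$ be the concatenation of the strings $w$, in order\\
\>Endfor\\
\>Output $(1,v_0,0^n)$
\end{tabbing}
\end{algorithm}

\begin{theorem}\label{thm:self}
Let $F$ be a device of the model~$\cM$ on $2n+1$ variables whose code has at most $n^4$ bits. Suppose that $\Reduce(F,y)$ is an address reduction of~$F$ at~$y$ for every $y\in\zo^n$. Then $u=\Refute(F)$ satisfies $F(u)\ne H_\cM(u)$.
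\end{theorem}

\begin{proof}
Suppose first that the algorithm halts inside the loop, with output $u=(0,y,x^a)$. Then
\[
F(u)=\TT(w)[a]\ne y[a]=y[\addr(x^a)]=H_\cM(u).
\]

Otherwise $\TT(w)=y$ holds for every block~$y$ that the algorithm examines. So $\Step(v_{j-1})=v_j$ for $1\le j\le3k$, and by induction on~$j$,
\begin{equation}\label{eq:unfold}
\Step^j(v_0)=v_j .
\end{equation}
The string $v_0$ has $n$ bits, and $v_{3k}$ is a padded code of~$F$. For $u=(1,v_0,0^n)$ we obtain
\[
H_\cM(u)=1-\Eval(v_{3k},u)=1-F(u).\qedhere
\]
\end{proof}

The algorithm makes fewer than $2n^3$ calls to $\Reduce$. Together with Lemmas \ref{lem:codes}(b), \ref{lem:reduce} and~\ref{lem:growth}, this proves the algorithmic form of our result.

\begin{theorem}\label{thm:refuter}
There is a deterministic algorithm that, given a De Morgan formula~$F$ on $2n+1$ variables of size at most $S(n)=n^{3-o(1)}$, finds in time polynomial in~$n$ an input~$u$ with $F(u)\ne H_\DM(u)$.
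\end{theorem}

\section{Formalization in \texorpdfstring{$\PV$}{PV1}}\label{sec:formal}

\subsection{Preliminaries for bounded arithmetic}

We recall what we need about~$\PV$; see \cite{Kra95,Oli25} for details. Its language has a symbol for every polynomial-time algorithm built by composition and limited recursion on notation. We call these \emph{PV functions}. The theory proves their defining equations, and it proves induction for quantifier-free formulas. A number is a \emph{length} if it is the bit length~$|Z|$ of some~$Z$. Lengths are closed under addition and multiplication, and a number smaller than a length is a length.

We use the following standard capabilities of the theory.
\begin{itemize}
\item[(i)] A loop defines a PV function if its number of iterations and the size of its state are bounded by lengths. Loop invariants that can be checked in polynomial time can be proved by induction.
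\item[(ii)] Quantifying over an explicit list, or minimizing over it, is a polynomial-time operation whose defining property is provable.
\item[(iii)] Sums of integers indexed by explicit lists can be compared termwise and rearranged. In particular, the least term of a nonempty list is at most the average.
\item[(iv)] Devices can be parsed, coded and evaluated. A polynomial-time property of the nodes of a device can be proved by structural induction.
\item[(v)] Every true quantifier-free sentence is provable.
\end{itemize}

Equivalence of two formulas is not known to be a polynomial-time property, so we may not use it as an induction hypothesis. Instead we fix the input as a parameter, and use induction on the statement that two values are equal.

The theory $\SOT$, in the same language, also has induction up to lengths for $\Sigma^b_1$ formulas, that is, for $\mathsf{NP}$ properties. By Buss's theorem~\cite{Bus86}, every $\forall\Sigma^b_1$ sentence provable in~$\SOT$ is provable in~$\PV$. We need this only in Section~\ref{sec:general}.

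\subsection{Formalizing the statement of the lower bound}

Let $f$ be a PV function with values in~$\zo$. Let $R(n)$ be a size bound, computed by a PV function from any string of length~$n$. The sentence $\LB_\cM(f,R)$ is the universal closure of
\begin{multline*}
n=|Z|=2^k\ \wedge\ k\ge16\ \wedge\ \text{``$F$ is a device of $\cM$ on $2n+1$ variables''}\ \wedge\ \size(F)\le R(n)\\
\rightarrow\ (\exists u\in\zo^{2n+1})\ \Eval_\cM(F,u)\ne f(u).
\end{multline*}
This is the succinct formalization of~\cite{MP20}: the number of variables is only assumed to be a length.

\begin{theorem}\label{thm:main}
Let $S$ be the function in~\eqref{eq:S}, so that $S(n)=n^{3-o(1)}$.
\begin{description}
\item[\rm (a)] $\PV$ proves $\LB_\DM(H_\DM,S)$. The witness is provably $u=\Refute(F)$.
\item[\rm (b)] For every rational $\epsilon>0$ there is an $n_0$ such that $\PV$ proves $S(n)\ge n^{3-\epsilon}$ for all lengths $n=2^k\ge n_0$.
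\end{description}
\end{theorem}

The theorem is proved in the next subsection. First we note its propositional consequence. With the witness substituted, the sentence in~(a) is universal. By Cook's theorem~\cite{Coo75}, the propositional translations of a universal theorem of~$\PV$ have polynomial-size extended Frege proofs.

\begin{corollary}\label{cor:EF}
The tautologies of size polynomial in~$n$ that express ``every De Morgan formula~$F$ of size at most~$S(n)$ differs from $H_\DM$ at $\Refute(F)$'' have polynomial-size extended Frege proofs.
\end{corollary}

\subsection{Formalizing the proof of the lower bound}

We now prove Theorem~\ref{thm:main}. The first five steps are arguments inside~$\PV$. In them, $t\ge2$ is any number such that $2^{t^3}$ is a length, and the other size parameters are lengths.

\smallskip
\textbf{The first step} is to define $\sigma(t)$ by exhaustive search. A formula of size at most~$t^2$ on at most $t^3$ variables has a code of $O(t^2\log t)$ bits. The set $\Omega_t^{t^2}$ has at most $2^{2t^3}$ elements, and there are $2^{t^2}$ assignments to $t^2$ variables. So all these formulas, restrictions and assignments can be listed by PV functions from the unary string of length~$2^{t^3}$.

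Let $\chi$ be a De Morgan formula of size at most~$t^2$ on $t^2$ variables. Define $\Min(\chi)$ to be the first De Morgan formula of least size in the list that has the same truth table as~$\chi$. The formula $\chi$ itself is a candidate. So by~(ii), $\PV$ proves
\begin{equation}\label{eq:min}
\Min(\chi)(z)=\chi(z)\qquad\text{and}\qquad1\le\size(\Min(\chi))\le t^2 .
\end{equation}
Inside the theory, $\size(\Min(\chi))$ takes the place of~$L(\chi)$. Definition~\ref{def:sigma} then describes $\sigma(t)$ as the maximum of an explicit list of averages, rounded up. Hence $\PV$ proves $1\le\sigma(t)\le t^2$, and it proves
\begin{equation}\label{eq:sigma}
\sum_{\rho\in\Omega_t^{t^2}}\size(\Min(\phi|_\rho))\le\sigma(t)\,|\Omega_t|^{t^2}
\end{equation}
for every De Morgan formula~$\phi$ of size at most~$t^2$ on $t^2$ groups. This uses only the definition of~$\sigma$, and not Theorem~\ref{thm:tal}.

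\smallskip
\textbf{The second step} is Lemma~\ref{lem:cut}. The sizes, types, paths and segments are computed by loops over the nodes of~$G$. The bound on~$q$ is obtained by counting nodes and adding the sizes of disjoint subformulas, so it is provable by (iii) and~(iv).

For correctness, fix an input. Induction along a segment shows that $B[0]\le B[1]$ on this input, which gives~\eqref{eq:segment} for both values of~$\xi$. Structural induction then shows that the old and new formulas have equal values at the top of every segment and at every node of type $0$ or~$2$. The root is one of these nodes.

\smallskip
\textbf{The third step} is Theorem~\ref{thm:round}. Number the groups in~$I_j$ as $1,\dots,t^2$. Then $G_j$ becomes one of the formulas in~\eqref{eq:sigma}, and $c_j$ is a function on~$\Omega_t^{t^2}$.

Suppose $\rho_1,\dots,\rho_g$ have been chosen. For $\tau\in\Omega_t^{t^2}$, let $\tau^{j,g}$ be obtained from~$\tau$ by overwriting the coordinate of each group $g'\in I_j$ with $g'\le g$ by~$\rho_{g'}$. We represent $\Phi_g$ by the integer
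\[
\Psi_g=|\Omega_t|^{t^2}\Phi_g=\sum_{j=1}^q\ \sum_{\tau\in\Omega_t^{t^2}}c_j(\tau^{j,g}).
\]
This sum is indexed by an explicit list.

Summing $\Psi_g$ over all choices of~$\rho_g$ gives $|\Omega_t|\,\Psi_{g-1}$. Indeed, if $g\notin I_j$, the $j$-th inner sum does not change. If $g\in I_j$, the identity for the $j$-th inner sum follows by exchanging $\rho_g$ with the coordinate of~$\tau$ that it overwrites. So by~(iii), the minimizing choice satisfies $\Psi_g\le\Psi_{g-1}$.

Induction on~$g$ gives $\Psi_N\le\Psi_0$, and \eqref{eq:sigma} gives $\Psi_0\le q\sigma(t)|\Omega_t|^{t^2}$. This is the size bound. For correctness, fix~$z$. By~\eqref{eq:min} we have $G'_j(z)=G_j(\rho(z))$ for every~$j$. Induction over~$T$ and the second step give $G'(z)=G(\rho(z))$.

\smallskip
\textbf{The fourth step} is the iteration in Lemma~\ref{lem:iterate}. We define the loop so that it stops if a formula exceeds size~$st^{7r}$, which is a length. It is then a PV function by~(i). The inequality~\eqref{eq:sizes} is quantifier-free and follows by induction on~$i$ from the third step. In particular, the loop never stops early.

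For correctness, fix~$a$, and define $z^{(r)}=a$ and $z^{(i-1)}=\rho^{(i)}(z^{(i)})$. Consider the statement
\[
G^{(i)}(z^{(i)})=\psi(a),\quad\text{and the row parities of $z^{(i)}$ are $a$}.
\]
It is quantifier-free, and it holds for $i=r$. It passes from $i$ to $i-1$ by the third step, and because group restrictions preserve parities. The case $i=0$ is Lemma~\ref{lem:iterate}(b).

In Lemma~\ref{lem:reduce}, the numbers $2^{t^3}$, $s_t$ and $t^{r_t}$ are at most~$n$, so they are lengths. Lemma~\ref{lem:codes} needs only elementary inequalities and the count of the symbols of a formula. Therefore $\PV$ proves that $\Reduce(F,y)$ is an address reduction whenever $\size(F)\le S(n)$.

\smallskip
\textbf{The fifth step} is Theorem~\ref{thm:self}. All the strings $v_j$ and $\Step^j(v_0)$, for $j\le3k$, have at most $n^4$ bits. So by~(i), both $H_\cM$ and the transcript of Algorithm~\ref{alg:refute} are given by PV functions.

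If the algorithm halts inside the loop, the conclusion follows from one instance of the fourth step. Otherwise $\Step(v_{j-1})=v_j$ holds block by block, and \eqref{eq:unfold} follows by quantifier-free induction on~$j$. The defining equation of~$H_\cM$ then gives $H_\cM(u)=1-F(u)$. This step does not depend on the model. It completes the proof of Theorem~\ref{thm:main}(a).

\smallskip
\textbf{The sixth step} is the estimate in part~(b). Here we begin outside the theory. Choose an integer $d\ge2$ with $2/d\le\epsilon$, and put $\delta=1/d$. By Lemma~\ref{lem:sigma}, there is a natural number $t\ge2$ with
\[
(6\sigma(t))^d\le t .
\]
For this fixed~$t$, the expression $\sigma(t)$ is a closed term. The inequality is thus a true quantifier-free sentence, and $\PV$ proves it by~(v).

By induction on~$r$, the theory proves $((6\sigma(t))^r)^d\le t^r$ for $r\le r_t$. The rest of the proof of the first claim of Lemma~\ref{lem:growth} is elementary arithmetic, once fractional exponents are cleared by taking $d$-th powers. Finally, $\PV$ proves $(64k^4)^d\le2^k$ for all $k$ above a fixed constant, by induction on~$k$. So it proves $S(n)\ge n^{3-2\delta}\ge n^{3-\epsilon}$ for all large~$n$. This completes the proof of Theorem~\ref{thm:main}.\qed

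\section{Further lower bounds in \texorpdfstring{$\PV$}{PV1}}\label{sec:further}

\subsection{Nechiporuk's bounds}

For the other two models, address reductions come from Nechiporuk's choice of a block of variables that occurs rarely~\cite{Nec66}.

\begin{theorem}\label{thm:nechiporuk}
$\PV$ proves $\LB_\BF(H_\BF,hm)$ and $\LB_\BP(H_\BP,h'm)$, with Algorithm~\ref{alg:refute} providing the witness. Here
\[
hm=\Omega\Bigl(\frac{n^2}{\log n\,\log\log n}\Bigr)
\qquad\text{and}\qquad
h'm=\Omega\Bigl(\frac{n^2}{\log^2n}\Bigr).
\]
\end{theorem}

\begin{proof}
We argue in~$\PV$. Both size bounds are at most~$n^2$, so Lemma~\ref{lem:codes}(b) applies. By the fifth step above, it suffices to compute address reductions.

Given $F$, choose the column of the matrix~$x$ whose variables label the fewest leaves or nodes. There are at most $h$ such leaves in the first case, and at most $h'$ such nodes in the second. Let $x^a$ have $a$ in this column and zeros elsewhere. Then $\addr(x^a)=a$. By Lemma~\ref{lem:codes}(a), it remains to compute a device of size at most $h$, respectively~$h'$, for the function $a\mapsto F(0,y,x^a)$.

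Suppose $F$ is a formula. Substitute the fixed values and simplify from the leaves upwards. We turn each subformula into either a constant or a constant-free formula with no more literal leaves than before. A gate with two constant children becomes a constant. A gate with exactly one constant child becomes a constant, the other child, or the negation of the other child. A negation is absorbed into that child's top gate or literal. Other gates are kept. The result has size at most $\max\{1,h\}=h$. For each fixed~$a$, structural induction shows that values are preserved.

Suppose $F$ is a branching program. Keep the two sinks and the nodes that read the chosen column. Define $\nu(v)$ by recursion from the sinks backwards. If $v$ is kept, then $\nu(v)=v$. Otherwise $\nu(v)=\nu(v')$, where $v'$ is the successor selected by the fixed value of the variable of~$v$. Apply $\nu$ to the start node and to the successors of the kept nodes, and renumber the kept nodes in order. The new program has size at most~$h'$. For each fixed~$a$, backward induction shows that the old program has the same value at~$v$ as the new one has at~$\nu(v)$.
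\end{proof}

Theorem~\ref{thm:refuter} and Corollary~\ref{cor:EF} therefore have analogues for these two models.

\subsection{Parity}\label{sec:parity}

Deterministic shrinkage alone gives a nearly optimal bound for parity. In this subsection $n$ is any length.

\begin{theorem}\label{thm:parity}
For every rational $\epsilon>0$ there is an $n_0$ such that $\PV$ proves the following. If $n\ge n_0$ is a length, then every De Morgan formula on $n$ variables of size at most $n^{2-\epsilon}$ differs from parity on some input.
\end{theorem}

\begin{proof}
Choose $\delta=1/d$ with $3\delta\le\epsilon$. As in the sixth step, fix $t$ such that $\PV$ proves $6\sigma(t)\le t^\delta$. Now argue in~$\PV$. Let $r$ be the largest integer with $2(6\sigma(t)\,t)^r\le n$. Then $t^{(1+\delta)(r+1)}>n/2$, so for large~$n$,
\[
t^{2r}>t^{-2}(n/2)^{2-2\delta}\ge n^{2-\epsilon}.
\]

Let $K=(6\sigma(t))^r+1$, so that $Kt^r\le n$. Arrange $Kt^r$ variables of the given formula~$F$ as a matrix, and set the others to zero. Lemma~\ref{lem:iterate} with $s=1$ gives a formula~$\psi$ on $K$ variables with fewer than $K$ leaves. Some variable, say the $i$-th, does not occur in~$\psi$. Hence $F$ takes the same value on $\pi(0^K)$ and on~$\pi(e_i)$. These inputs have different parities, so $F$ is wrong on one of them.
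\end{proof}

\subsection{Removing a counting argument in general}\label{sec:general}

The argument of Theorem~\ref{thm:self} is not specific to Andreev's function. It removes from a fixed-polynomial lower bound any counting step whose decompressor does not depend on the device.

\begin{theorem}\label{thm:general}
Let $\cM$ be one of the three models, let $c$ be a positive integer, and let $f$, $D$ and~$R$ be PV functions. Suppose $\PV$ proves that $D$ maps $\zo^{n/2}$ into~$\zo^n$, and that devices of size at most~$R(n)$ on $2n+1$ variables have codes of at most $n^{c+1}$ bits. Suppose also that $\SOT$ proves, for all lengths $n=2^k$ with $k\ge16$:
\begin{quote}
if some $y\in\zo^n$ is not in $D(\zo^{n/2})$, then every device of size at most~$R(n)$ on $2n$ variables differs from~$f$ on some input.
\end{quote}
Then $\PV$ proves $\LB_\cM(f',R)$ for a PV function~$f'$ with $f'(0,y,x)=f(y,x)$.
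\end{theorem}

\begin{proof}
Define $\Step$ with $D$ in place of~$\TT$, and let
\[
f'(1,y,x)=1-\Eval(\Step^{ck}(y),(1,y,x)).
\]
The sentence $\LB_\cM(f',R)$ is $\forall\Sigma^b_1$. By Buss's theorem, it suffices to prove it in~$\SOT$.

Let $F$ have size at most~$R(n)$. If $D$ misses some string of length~$n$, apply the hypothesis to the device obtained from~$F$ by setting its first variable to zero.

Otherwise every $n$-bit block has a preimage under~$D$. By $\Sigma^b_1$ induction on the number of blocks, every string whose length is a multiple of~$n$ has a preimage under~$\Step$. Let $w$ be the code of~$F$, padded to $n^{c+1}$ bits. A second $\Sigma^b_1$ induction, on $j\le ck$, gives a string~$v$ of length $2^{ck-j}n$ with $\Step^j(v)=w$. For $j=ck$ this string has $n$ bits, and $F$ differs from~$f'$ at $(1,v,0^n)$.
\end{proof}

\begin{thebibliography}{CLOW26}
\small

\bibitem[And87]{And87} A.~E. Andreev. On a method for obtaining more than quadratic effective lower bounds for the complexity of $\pi$-schemes. \emph{Moscow Univ. Math. Bull.} 42(1), 1987.

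\bibitem[Bus86]{Bus86} S.~R. Buss. \emph{Bounded Arithmetic}. Bibliopolis, 1986.

\bibitem[CDJ26]{CDJ26} M.~Carmosino, N.~Dang and T.~Jackman. Constructive separations from gate elimination. arXiv:2604.23958, 2026.

\bibitem[CJSW21]{CJSW21} L.~Chen, C.~Jin, R.~Santhanam and R.~Williams. Constructive separations and their consequences. \emph{FOCS}, 2021.

\bibitem[CJW20]{CJW20} L.~Chen, C.~Jin and R.~Williams. Sharp threshold results for computational complexity. \emph{STOC}, 2020.

\bibitem[CKK+25]{CKK25} M.~Carmosino, V.~Kabanets, A.~Kolokolova, I.~C. Oliveira and D.~Tsintsilidas. Provability of the circuit size hierarchy and its consequences. \emph{ITCS}, 2025.

\bibitem[CLO24]{CLO24} L.~Chen, J.~Li and I.~C. Oliveira. Reverse mathematics of complexity lower bounds. \emph{FOCS}, 2024.

\bibitem[CLOW26]{CLOW26} L.~Chen, J.~Li, I.~C. Oliveira and R.~Williams. A theory for probabilistic polynomial-time reasoning. 2026.

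\bibitem[Coo75]{Coo75} S.~A. Cook. Feasibly constructive proofs and the propositional calculus. \emph{STOC}, 1975.

\bibitem[CTW23]{CTW23} L.~Chen, R.~Tell and R.~Williams. Derandomization vs refutation: a unified framework for characterizing derandomization. \emph{FOCS}, 2023.

\bibitem[GGM86]{GGM86} O.~Goldreich, S.~Goldwasser and S.~Micali. How to construct random functions. \emph{J. ACM} 33(4), 1986.

\bibitem[H{\aa}s98]{Has98} J.~H{\aa}stad. The shrinkage exponent of De Morgan formulas is 2. \emph{SIAM J. Comput.} 27(1), 1998.

\bibitem[IMZ19]{IMZ19} R.~Impagliazzo, R.~Meka and D.~Zuckerman. Pseudorandomness from shrinkage. \emph{J. ACM} 66(2), 2019. Preliminary version in \emph{FOCS}, 2012.

\bibitem[Je\v{r}04]{Jer04} E.~Je\v{r}\'abek. Dual weak pigeonhole principle, Boolean complexity, and derandomization. \emph{Ann. Pure Appl. Logic} 129, 2004.

\bibitem[Khr71]{Khr71} V.~M. Khrapchenko. Complexity of the realization of a linear function in the class of $\Pi$-circuits. \emph{Math. Notes} 9, 1971.

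\bibitem[KLOR26]{KLOR26} O.~Korten, J.~Li, I.~C. Oliveira and H.~Ren. Approximate counting and the provability of combinatorial principles. arXiv:2611.33356, 2026.

\bibitem[KO17]{KO17} J.~Kraj\'{\i}\v{c}ek and I.~C. Oliveira. Unprovability of circuit upper bounds in Cook's theory PV. \emph{Log. Methods Comput. Sci.} 13(1), 2017.

\bibitem[Kor22]{Kor22} O.~Korten. Derandomization from time-space tradeoffs. \emph{CCC}, 2022.

\bibitem[Kra95]{Kra95} J.~Kraj\'{\i}\v{c}ek. \emph{Bounded Arithmetic, Propositional Logic, and Complexity Theory}. Cambridge University Press, 1995.

\bibitem[KRT17]{KRT17} I.~Komargodski, R.~Raz and A.~Tal. Improved average-case lower bounds for De Morgan formula size: matching worst-case lower bound. \emph{SIAM J. Comput.} 46(1), 2017.

\bibitem[MP20]{MP20} M.~M\"uller and J.~Pich. Feasibly constructive proofs of succinct weak circuit lower bounds. \emph{Ann. Pure Appl. Logic} 171(2), 2020.

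\bibitem[Nec66]{Nec66} E.~I. Nechiporuk. On a Boolean function. \emph{Soviet Math. Dokl.} 7, 1966.

\bibitem[Oli25]{Oli25} I.~C. Oliveira. Meta-mathematics of computational complexity theory. \emph{SIGACT News}, 2025. arXiv:2504.04416.

\bibitem[PWW88]{PWW88} J.~B. Paris, A.~J. Wilkie and A.~R. Woods. Provability of the pigeonhole principle and the existence of infinitely many primes. \emph{J. Symbolic Logic} 53(4), 1988.

\bibitem[Raz95]{Raz95} A.~A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. In \emph{Feasible Mathematics II}. Birkh\"auser, 1995.

\bibitem[Sub61]{Sub61} B.~A. Subbotovskaya. Realizations of linear functions by formulas using $\vee$, $\&$, $\neg$. \emph{Soviet Math. Dokl.} 2, 1961.

\bibitem[SW14]{SW14} R.~Santhanam and R.~Williams. On uniformity and circuit lower bounds. \emph{Comput. Complexity} 23(2), 2014.

\bibitem[Tal14]{Tal14} A.~Tal. Shrinkage of De Morgan formulae by spectral techniques. \emph{FOCS}, 2014.

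\bibitem[Tal17]{Tal17} A.~Tal. Formula lower bounds via the quantum method. \emph{STOC}, 2017.

\end{thebibliography}

\end{document}
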